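# The exact threshold at which unequal discs beat the hexagonal packing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every packing of the plane by discs with radii in $[q,1]$, where $q=0.6585340820\ldots$, has density at most $\pi/\sqrt{12}$. A construction of Connelly and Pierre shows that $q$ cannot be lowered. This proves their density conjecture and solves a problem going back to L. Fejes Tóth. The previous bound, $0.74299$, was obtained by Blind in 1969.

## 1. Introduction

A packing is a family of discs with disjoint interiors. Its density is the upper limit of the covered fraction of $[-k,k]^2$ as $k\to\infty$. For equal discs the maximum is $\pi/\sqrt{12}$. How unequal must the discs be to do better? Let $q_H$ be the infimum of those $t$ for which every packing with radii in $[t,1]$ has density at most $\pi/\sqrt{12}$. The problem of finding $q_H$ goes back to Fejes Tóth [5]; see the survey [7, §4].

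**Previous results.**

- Florian [9] proved $q_H\le0.906\ldots$, and Blind [2] proved $q_H\le0.74299\ldots$.
- Fejes Tóth [5] showed $q_H\ge0.6457$. Connelly and Pierre [3] deformed packing 53 of Fernique, Hashemi and Sizova [8] and obtained $q_H\ge q=0.6585340820\ldots$. They conjectured equality; see also [4, 7].
- For packings with only two radii, Fernique [6] proved the hexagonal bound by computer for ratios at least $0.6468$.
- Zhang [12] recently gave a computer-assisted proof of Conjecture 1 of Connelly and Zhang [4]: a non-hexagonal *triangulated* packing has radius ratio at most $0.65105\ldots$. This does not bound $q_H$ from above. The Connelly–Pierre packing itself is not triangulated.

**Theorem.** *Every packing of discs with radii in $[q,1]$ has density at most $\pi/\sqrt{12}$. Hence $q_H=q=0.6585340820\ldots$*

No assumption is made on periodicity, contacts, or the number of radii.

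Like the classical arguments, the proof uses power cells and Euler's formula. We add angle-dependent potentials, an idea from the work of Heppes [10], Kennedy [11] and Bédaride–Fernique [1] on fixed radii. Our potentials depend on the radius. Their parameters come from the equilibrium conditions of the extremal packing, in the spirit of the stresses in [4]. Monotonicity and concavity reduce the proof to the explicit evaluations given below, which can be checked with a calculator. Decimals in equalities are rounded.

## 2. Set-up

### The constant $q$

Let $\alpha(r_1;r_2,r_3)$ be the angle at the first centre in the triangle of three mutually tangent discs. Write $\alpha_i$ for the three angles and $\rho=\sqrt{r_1r_2r_3/(r_1+r_2+r_3)}$ for the inradius. We use the standard formulas
$$\tan\frac{\alpha_i}2=\frac{\rho}{r_i},\qquad r_j\frac{\partial\alpha_i}{\partial r_j}=\gamma_{ij}:=\frac{\rho}{r_i+r_j}\quad(j\ne i),\qquad r_i\frac{\partial\alpha_i}{\partial r_i}=-\sum_{j\neq i}\gamma_{ij}.$$

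The Connelly–Pierre packing has radii $q=0.65853408$, $p=0.83854543$ and $1$, with equal frequencies. Put $\alpha_*=\alpha(q;p,1)$ and $\theta_*=2\pi-4\alpha_*$. Its closing condition, and the condition that its density be $\pi/\sqrt{12}$, read
$$\alpha(p;p,1)+2\alpha(p;q,1)=\pi,\tag{1}$$
$$4\sqrt{pq(1+p+q)}+p\sqrt{1+2p}+\tfrac12(1+q)^2\sin\theta_*=2\sqrt3\,(1+p^2+q^2).\tag{2}$$
By [3, §4], every smaller ratio admits a packing of density greater than $\pi/\sqrt{12}$. So only the upper bound needs proof.

Set $\kappa=2\sqrt3-\pi$ and $\theta_0=\alpha(q;q,1)=\arccos\frac q{1+q}$. Then
$$\kappa=0.322509,\quad\theta_0=1.162488,\quad\alpha_*=1.240251,\quad\alpha(q;1,1)=1.294368,\quad\theta_*=1.322182.$$

### Triangles and charges

A *triangle* consists of three discs with disjoint interiors, non-collinear centres and radii $r_i\in[q,1]$. Its angles are $\theta_i$. Each vertex has a label: S if $r<0.8$, and either M or L if $r\ge0.8$.

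Put $R_i=\sqrt{r_i^2+q^2}$. A side is *tight* if its length is $r_i+r_j$, and *long* if its length is at least $R_i+R_j$. A triangle is *tight* if all its sides are tight. It is *wide* if it has a long side, and *narrow* otherwise.

With constants $w_p,\mu,\eta$ fixed below, let
$$\nu(r)=\frac{r^2}6+w(r),\qquad w(r)=\begin{cases}0.01,&r<0.8,\\ \min\{w_p+\mu(r-p),\,0.21\},&r\ge0.8.\end{cases}$$
Define $\nu_i=\nu(r_i)$ and $\kappa_i=\kappa r_i^2/6$ at S- and M-vertices. Define $\nu_i=0$ and $\kappa_i=\kappa r_i^2/7-\eta$ at L-vertices. The *charge* of a corner is $\chi_i=\kappa_i+\nu_i(\theta_i-\pi/3)$. Put
$$\Lambda(T)=\operatorname{area}(T)-\sum_i\big(\tfrac12r_i^2\theta_i+\chi_i\big).$$
For tight triangles we write $\Lambda(r_1,r_2,r_3)$, where an entry written as $1$ has label L.

Let $h(\theta)=\tan\frac\theta2-\frac1{\sqrt3}-\frac23(\theta-\frac\pi3)$. By convexity, $h\ge0$. A tight triangle has area $\sum r_i^2\tan(\alpha_i/2)$, so
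$$\Lambda=\sum_{\rm S,M}\Big[r_i^2h(\alpha_i)-w(r_i)\big(\alpha_i-\tfrac\pi3\big)\Big]+\sum_{\rm L}\Big[r_i^2\big(\tan\tfrac{\alpha_i}2-\tfrac{\alpha_i}2-\tfrac\kappa7\big)+\eta\Big].\tag{3}$$
Differentiating within the family of tight triangles gives
$$r_i\partial_i\Lambda=\sum_{j\ne i}(\nu_i-\nu_j)\gamma_{ij}+\begin{cases}2r_i^2h(\alpha_i)-r_iw'(r_i)(\alpha_i-\frac\pi3),&\text{S, M},\\ 2r_i^2(\tan\frac{\alpha_i}2-\frac{\alpha_i}2-\frac\kappa7),&\text{L}.\end{cases}\tag{4}$$

### The parameters

Let $\nu_0=\nu(q)=0.082278$ and
$$\sigma=\tfrac12(1+q)^2\cos\theta_*+\tfrac12(1-q^2)-\nu_0=0.539312.$$
Define $w_p,\mu,\eta$ exactly by
$$\partial_1\Lambda(p,p,1)=0,\qquad \frac{d}{dr}\big[\Lambda(q,r,1)-\sigma\alpha(q;r,1)\big]_{r=p}=0,\qquad\Lambda(p,p,1)=0.\tag{5}$$
These equations are linear, with solution
$$w_p=0.157366,\qquad\mu=1.84202,\qquad\eta=0.0222101.$$
Thus $w$ is nondecreasing, $w(0.8)=0.086365$, and $w$ reaches $0.21$ at $p_1=0.867119$. We record the following values.

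| $r$ (label) | $q$ (S) | $0.8^-$ (S) | $0.8$ (M) | $p$ (M) | $p_1$ (M) | $1$ (L) |
|---|---|---|---|---|---|---|
| $\alpha(q;r,1)$ | 1.162488 | 1.225392 | 1.225392 | 1.240251 | 1.250735 | 1.294368 |
| $\Lambda(q,r,1)$ | 0.000519 | 0.006654 | 0.006507 | 0.012399 | 0.019169 | 0.027507 |

Write $\Lambda_M=\Lambda(q,p,1)$. Let $\Lambda_*=0.043022$ be the value of $\Lambda$ on the SLL triangle with radii $q,1,1$ whose two sides at S are tight and enclose the angle $\theta_*$. Put $U(r)=\frac\pi3\nu(r)-\frac\kappa6r^2$, an increasing function.

In the six triangles whose areas appear in (2), the angles belonging to each radius add up to $2\pi$. Summing $\Lambda$ over them therefore gives the exact identity
$$\Lambda_*+4\Lambda_M=7\eta-U(q)=:D=0.09262.\tag{6}$$

### Scores

Let $Z(r,u)=(r^2+u^2)\arctan(u/r)-ru$. This is the area of a circular segment whose chord has length $2u$ and lies at distance $r$ from the centre. Put $Z_i=Z(r_i,q)$ and
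$$K_i=r_i^2\tan\tfrac{\theta_i}2-\tfrac12R_i^2\theta_i+Z_i\quad\text{if }r_i\tan\tfrac{\theta_i}2\ge q,\qquad K_i=0\quad\text{otherwise}.$$
The *tangent kite* of a corner is bounded by its two sides and by the tangents to the disc perpendicular to them. The number $K_i\ge0$ is the area of the part of this kite farther than $R_i$ from the vertex.

Let $\operatorname{lens}_{ij}$ be the area of intersection of the enlarged discs of radii $R_i,R_j$. It vanishes for long sides. Put
$$B(T)=\frac\pi2q^2-\frac12\sum_{i<j}\operatorname{lens}_{ij}+\sum_i(K_i-\chi_i).$$
The *score* of $T$ is $\Lambda(T)$ if $T$ is narrow, and $B(T)$ if $T$ is wide.

### Payments

Fix a total order on the vertices in which smaller radii come earlier. A corner at an S-vertex $v$ has one of five types, according to the other two vertices:

- NN: neither is L;
- LL or ML: they have these labels;
- SL or SL⁻: one is L, and the other is an S-vertex that is respectively later or earlier than $v$.

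For a corner of angle $\theta$, write $x=\theta-\theta_0$, $y=\theta-\theta_*$ and $z=\theta-\alpha_*$.

Let $G(x)=2q^2(\sin(\theta_0+x)-\sin\theta_0)+0.08x$ from $x=0$ up to its first maximum. Let $G$ be constant afterwards and zero for $x\le0$. Define $G^+$ in the same way, with $0.09$ in place of $0.08$. Both are concave on $x\ge0$, with slopes in $[0,0.435]$, and
$$G\le0.1077,\qquad G\le G^+\le0.1128.$$

Let $z_0=\sqrt{0.0002}$. Put $\psi(z)=3z^2$ for $z\le z_0$ and $\psi(z)=0.0006$ for $z\ge z_0$. Define:

| $X$ | $F_X(\theta)$ | $\theta_X$ | $F_X(\theta_X)$ | $G(\theta_X-\theta_0)$ |
|---|---|---|---|---|
| SL | $\max\{0.093x,\ 0.5x-0.0252\}$ | 1.34 | 0.06356 | 0.06250 |
| ML | $\max\{0.093x,\ \Lambda_M+\sigma z+\psi(z)\}$ | 1.325 | 0.05871 | 0.05823 |
| LL | $\max\{0.0275,\ \Lambda_*+\sigma y-0.69y^2\}$ | 1.39 | 0.07642 | 0.07536 |

The *payment* $\varphi$ of a corner is defined as follows.

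- For type NN it is $G^+(x)$, and for type SL⁻ it is $G(x)$.
- For $X\in\{\rm SL,ML,LL\}$ it is $\min\{F_X,G\}$ on $[\theta_0,\theta_X]$, and $G$ elsewhere. For LL we then take the maximum with $0.0275$.
- At M- and L-vertices it is $0$.

Each $\varphi$ is a continuous nondecreasing function of $\theta$, with slope at most $0.63$. It is constant for $\theta\le\theta_0$.

Call an S-vertex *minimal* if it has no earlier neighbour in the triangulation under consideration. Put $\varepsilon=0.0033$. The theorem follows from two inequalities.

**Proposition A.** *The score of every triangle is at least the sum of its payments.*

**Proposition B.** *Let $v$ be an S-vertex of degree $d\le5$ in a triangulation, with all its angles at most $2\theta_0$. Let $j$ be its number of L-neighbours if $v$ is minimal, and $j=0$ otherwise. Then the payments at $v$ satisfy*
$$\sum\varphi+\varepsilon j\ge(6-d)(D+3\varepsilon).$$

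## 3. Deduction of the theorem

Keep the discs contained in a large square and repeat them periodically. The discs lost along the boundary have negligible relative area. Add periodic families of discs of radius $q$ until no further such disc fits. It suffices to prove, for the resulting packing on a torus of area $A$, that
$$A\ge2\sqrt3\sum_vr_v^2.\tag{7}$$

The *power* of a point $o$ with respect to disc $v$ is $|o-v|^2-r_v^2$. The *cell* $C_v$ is the set where this power is smallest among all discs. It is a convex polygon containing disc $v$. Take the dual (weighted Delaunay) subdivision on the centres, and triangulate its faces periodically. After enlarging the period, this is a simplicial triangulation of the torus.

The cell $C_v$ is an intersection of half-planes whose normals are the edges at $v$. Hence it contains all tangent kites at $v$. Label a vertex with $r\ge0.8$ by L if its degree is at least 7, and by M otherwise.

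We use Stewart's identity: for $o=(1-t)v+tv'$,
$$|o-u|^2=(1-t)|v-u|^2+t|v'-u|^2-t(1-t)|v-v'|^2.$$

**Lemma 1.** *All angles are at most $2\theta_0$.*

*Proof.* Suppose an angle at $v$ is larger, and write $r=r_v$. The tip $v'$ of its tangent kite lies in $C_v$, and $|v-v'|\ge r(1+q)/q$. Let $o=(1-t)v+tv'$ be at distance $r+q$ from $v$. Then $1-t\ge\frac{1-q}{1+q}$.

For any other centre $u$, we have $|v-u|\ge r+r_u$ and $|v'-u|^2-r_u^2\ge|v'-v|^2-r^2$. Stewart's identity gives
$$|o-u|^2-(r_u+q)^2\ge2(1-t)r(r+r_u)-2q(r_u-r)\ge0.$$
So a disc of radius $q$ fits at $o$, a contradiction. ∎

**Lemma 2.** *The sum of all scores is at most $A-\pi\sum r_v^2-\sum\chi$. Also, $\Lambda(T)\ge B(T)$ for any triangle whose sides all have length at most $R_i+R_j$.*

*Proof.* Suppose $|v-v'|\le R_v+R_{v'}$. The *foot* of $vv'$ is its point of equal power $P$ with respect to both discs, and $P\le q^2$. By Stewart's identity, its power with respect to any third disc is at least $2q^2-P\ge P$. So the foot lies in both cells.

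Consequently a narrow triangle contains its point of equal power. The perpendiculars from this point to the sides cut the triangle into three pieces. The piece at $v$ is the part of $C_v$ in the angular sector of that corner.

Now consider the union of the sectors at $v$ belonging to wide triangles. Take a point of this union that is within distance $R_v$ of $v$ but outside $C_v$. The ray to it leaves $C_v$ through a side dual to a non-long edge $e$. The line of this side cuts a segment from the enlarged disc. The edge $e$ divides that segment into two halves, one for each adjacent triangle, and our point lies in one of them.

That half belongs to a wide triangle. Otherwise the ray would leave $C_v$ between the foot of $e$ and the equal-power point of a narrow triangle, and so would lie in a narrow sector.

Thus the part of $C_v$ in wide sectors has area at least the sum, over the wide corners at $v$, of $\frac12R_v^2\theta+K$ minus the two half-segments of that corner. Each lens is the union of two segments, so summing over $v$ proves the first claim. The same estimate, applied to the three pieces of a single triangle, proves the second. ∎

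At an S- or M-vertex of degree $d$, the charges add up to $\kappa r^2+(6-d)U(r)$. At an L-vertex they add up to at least $\kappa r^2-d\eta$. Let $\beta=7\eta+3\varepsilon=0.16537$. Euler's formula $\sum(6-d_v)=0$, Lemma 2 and Proposition A give
$$A-2\sqrt3\sum r_v^2\ \ge\ \sum\varphi+\sum_{\rm S,M}(6-d_v)\big(U(r_v)-\beta\big)+\sum_{\rm L}\big[(d_v-6)\beta-d_v\eta\big].$$

The term of an L-vertex equals $6\eta(d-7)+3\varepsilon(d-6)\ge\varepsilon\lfloor d/2\rfloor$. Minimal S-vertices are pairwise non-adjacent, so each L-vertex can give $\varepsilon$ to every minimal neighbour.

The M-terms are nonnegative because $U(0.8)=0.16774>\beta$. The terms of S-vertices of degree at least 6 are nonnegative because $U<0.088$ there. An S-vertex of degree $d\le5$ has a term at least $-(6-d)(\beta-U(q))=-(6-d)(D+3\varepsilon)$, which Proposition B covers. This proves (7). ∎

## 4. Proof of Proposition B

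Note that $D-\varepsilon<0.0894$, $D+\varepsilon<0.0960$, $D+3\varepsilon<0.1026$ and $2\pi-5\theta_0>0.4707$.

Call a corner at $v$ *low* if $\varphi<G(x)$. A low corner has type $X\in\{\rm SL,ML,LL\}$, with $\theta_0<\theta<\theta_X$ and $\varphi=F_X$. The formulas for $F_X$ give, for low corners,
$$\varphi\ge0.0275+0.5(x-0.132)^+\ \ \text{(LL)},\qquad\varphi\ge0.093x+0.407(x-0.0656)^+\ \ \text{(SL, ML)}.\tag{8}$$

Consider any set of corners at $v$ with $\sum x\ge0.4707$. Suppose it contains $k$ low LL corners and $l$ other low corners. Let $\xi\in[0,0.0656\,l]$ be the sum of $\min\{x,0.0656\}$ over the latter. Since $G$ is subadditive on $x\geq 0$ and has slope less than $0.5$, (8) gives
$$\sum\varphi\ge\Theta(k,\xi):=0.0275k+0.093\xi+G(0.4707-0.132k-\xi).$$
The function $\Theta$ is concave wherever the argument of $G$ is nonnegative. It has the following lower bounds.

| $(k,\xi)$ | $(0,0)$ | $(3,0)$ | $(0,.1968)$ | $(0,.2624)$ | $(1,.1968)$ | $(2,.1312)$ | $(3,.0656)$ |
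|---|---|---|---|---|---|---|---|
| $\Theta\ge$ | .1072 | .1119 | .1036 | .0950 | .0978 | .0969 | .0924 |

By concavity, the first three entries show that
$$k+l\le3\ \Longrightarrow\ \sum\varphi>D+3\varepsilon.\tag{9}$$

**Degrees 3 and 4.** An angle of at least $\pi/2$ pays at least $G(\pi/2-\theta_0)>0.1039$. In degree 3, all angles are at least $2\pi-4\theta_0>\pi/2$. In degree 4, the largest angle is at least $\pi/2$. The other three have $\sum x\ge2\pi-5\theta_0$, so (9) applies to them.

**Degree 5.** By (9) we may assume $k+l\ge4$. Then $v$ is minimal, since an earlier neighbour produces two corners of type SL⁻ or NN. We need $\sum\varphi\ge D+(3-j)\varepsilon$.

First suppose $k+l=4$. For $k\le3$, concavity and (9) show that it suffices to test $\xi=0.0656\,l$.

- If $k=4$, then $\sum\varphi\ge0.11$.
- If $k=3$, then $j\ge4$. If $k=1$ or $2$, then $j\ge3$. The table suffices in these cases.
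- If $k=0$, the fifth corner has type LL or NN. For LL, $j=3$ and the table suffices. For NN, $j=2$, and we may replace $G$ by $G^+$ in $\Theta$. This raises $0.0950$ to $0.0971>D+\varepsilon$.

Now suppose $k+l=5$, so that $l$ is even. If $k=5$, then $\sum\varphi\ge0.1375$. If $k=3$, then $j=4$, and (8) gives
$$\sum\varphi\ge0.0825+0.093(0.4707-0.396)>0.0894.$$
Let $k=1$, so $j=3$. If there is an SL corner, there are at least two, and
$$\sum\varphi\ge0.5(0.4707)-0.0385-2(0.0267)-2(0.0252)>0.093>D.$$

There remains the extremal case of one LL corner and four ML corners. Here $y+\sum z_i=0$, so (6) gives
$$\sum\varphi-D\ge\sum\psi(z_i)-(\Lambda_*+\sigma y-F_{\rm LL}).$$
The last bracket is at most $0.69y^2$. It is also at most $0.0006$ when $y\le0$; for $y\le-0.028$ this follows from $F_{\rm LL}\ge0.0275$.

If $y\ge0$, the negative $z_i$ alone give $\sum\psi(z_i)\ge\frac34y^2$. If $y<0$, then either some $z_i\ge z_0$ and $\sum\psi(z_i)\ge0.0006$, or $\sum\psi(z_i)=3\sum z_i^2\ge\frac34y^2$. ∎

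## 5. Proposition A for wide triangles

Let $m\in\{0,\nu_0\}$. Since $\sum(\theta_i-\pi/3)=0$,
$$B-\sum\varphi_i=\frac\pi2q^2-\Big(\frac12\sum\operatorname{lens}_{ij}+\sum Q_i\Big),\qquad Q_i=\kappa_i+(\nu_i-m)\big(\theta_i-\tfrac\pi3\big)-K_i+\varphi_i.$$
Call the expression in the large parentheses the *total*. As $\frac\pi2q^2>0.6812$, it suffices to bound the total by $0.6812$.

The function $Z(r,q)$ is convex and decreasing. At $r=q,\,0.8,\,1$ it equals $0.24754,\,0.21262,\,0.17636$. Checking endpoints gives
$$\tfrac12Z_i+\kappa_i\le0.1471\ \ \text{(S, M)},\qquad\tfrac12Z_i+\kappa_i\le0.1136\ \ \text{(L)}.\tag{10}$$

At an S- or M-vertex, $(\nu-m)\theta-K$ is largest at $\hat\theta=2\arctan(u/r)$, where $u^2=q^2+2(\nu-m)$. Hence
$$Z_i+Q_i-\varphi_i\le P_m(r):=\tfrac\kappa6r^2-\tfrac\pi3(\nu-m)+Z(r,u),\qquad P_m'(r)=-2rh(\hat\theta)+w'(r)\big(\hat\theta-\tfrac\pi3\big).$$
If $m=0$ or the label is M, then $u\ge r$. In that case $\hat\theta\ge\pi/2$ and $h(\hat\theta)\ge0.0735$. On $[0.8,p_1]$ we have $\hat\theta<1.85$, so $P_0$ is increasing there. Evaluating at $q$ and $p_1$ gives
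$$\begin{aligned}\text{S:}\quad&P_0\le0.3209-0.09(r-q),&&P_{\nu_0}\le0.2709;\\ \text{M:}\quad&P_0\le0.4132-0.127(r-p_1)^+,&&P_{\nu_0}\le P_0-\tfrac\pi6\nu_0\le P_0-0.043.\end{aligned}\tag{11}$$
At an L-vertex, $Q_i\le\kappa_i+\frac\pi3\nu_0\le0.1101$, so $Z_i+Q_i\le0.323$.

**At least two long sides.** Take $m=\nu_0$. Only one lens, say $\operatorname{lens}_{12}\le Z_1+Z_2$, can be nonzero. By the bounds above, every vertex has $Q_i\le0.194$ and $Q_i+\frac12Z_i\le0.283$. Some vertex has $\theta_i\le\pi/3$, and it has $Q_i\le0.111$ and $Q_i+\frac12Z_i\le0.2$. Whichever vertex this is, the total is at most $0.677$.

**Exactly one long side.** Let the long side be $12$, and let $v$ be the opposite vertex. Take $m=0$ if vertex 1 or 2 is L, and $m=\nu_0$ otherwise. Put $\tau=0.48(r_v-0.9)\le0.048$.

Let $g=|v2|-r_v-r_2$. The area of a lens is convex in the distance between the centres. Also, a circular segment has area at least $\frac23$ of chord times height. Therefore
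$$\tfrac12\operatorname{lens}_{v2}\le\tfrac12(Z_v+Z_2)-\tfrac23qg,\qquad\tfrac23q>0.439.$$

We claim that $g\ge\theta_1-\frac\pi3-\tau$. Assume the right side is positive. We have $\theta_1<\pi/2$, since $|v2|^2-|12|^2<1.21<|v1|^2$. Projecting onto a direction at angle $5\pi/12$ to the side $1v$ gives
$$|v2|\ge|v1|\cos\tfrac{5\pi}{12}+|12|\sin\big(\theta_1-\tfrac\pi{12}\big).$$
Insert $|v1|\ge r_v+r_1$ and $|12|\ge R_1+R_2$. The resulting bound on $g$ is smallest for $r_1=q$ and $r_2=1$, so
$$g\ge2.1286\sin\big(\theta_1-\tfrac\pi{12}\big)-0.7412r_v-0.8296.$$
This bound is concave in $(r_v,\theta_1)$. It exceeds $\theta_1-\frac\pi3-\tau$ at the four points with $r_v\in\{q,1\}$ and $\theta_1\in\{\frac\pi3+\tau,\frac\pi2\}$. The claim follows, and it also holds with 1 and 2 exchanged.

The total is therefore at most $Z_v+Q_v+W_1+W_2$, where
$$W_i=\tfrac12Z_i+Q_i-0.439\big(\theta_i-\tfrac\pi3-\tau\big)^+.$$
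By (10), $W_i\le0.1136$ at an L-vertex. At an S- or M-vertex,
$$W_i\le0.1471+(\nu_i-m)\tau,$$
with an extra $0.0275$ for type LL. For M this uses $\nu_i\le0.377$. For S it uses $\nu_i\le0.117$ and, when $x\ge0$,
$$G^+(x)\le0.435x-0.39x^2\le0.322(x+0.067)\le0.322\big(\theta_i-\tfrac\pi3-\tau\big).$$
The extra $0.0275$ can occur only if $v$ is L. Now apply (11).

- If $v$ is L, the total is at most $0.66$.
- If $v$ is M, then $P_0\le0.4132-0.34\tau^+$. The total is at most $0.6739+0.037\tau^+$ for $m=0$, and $0.6644+0.25\tau^+$ for $m=\nu_0$. Both are below $0.677$.
- If $v$ is S, then $\tau<0$. For $m=\nu_0$, the total is at most $0.2709+0.1128+0.2942=0.6779$. For $m=0$, we have $P_0+\nu_0\tau\le0.3114$ and $\varphi_v\le0.1077$. The total is then at most $0.3114+0.1077+0.1136+0.1471=0.6798$. ∎

## 6. Proposition A for tight triangles

**Lemma 3.** *A tight triangle has $\Lambda\ge0$. Suppose it has an S-corner of angle $\alpha=\theta_0+x$. Then:*

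- *for type LL, $\Lambda\ge\Lambda(q,1,1)\ge F_{\rm LL}(\alpha)$;*
- *for type NN, $\Lambda\ge0.435x$;*
- *for type $X\in\{\rm SL,ML\}$ and $x\ge0$, $\Lambda\ge F_X(\alpha)$.*

This implies Proposition A for tight triangles. Indeed, $\alpha(r;r,1)\le\theta_0$ for $r\ge q$. So a corner with $x>0$ has strictly the smallest radius, is not of type SL⁻, and is the only corner with a nonzero payment.

*Proof.* For labels LLL, all angles exceed $0.92$, and each summand in (3) is positive. If no vertex is L, then $\Lambda\ge0$ by (3) and Chebyshev's sum inequality, because larger radii have larger $w$ and smaller angles.

**Step 1: L-vertices may be given radius 1.** Let vertex $i$ be L, with radius $r$, and let vertex $j$ not be L. Put $t=\tan(\alpha_i/2)$. Then $t^2\le r_j/(r(1+r+r_j))$ and $\gamma_{ij}=tr/(r+r_j)$. The quantity $J=2r^2(t-\arctan t-\kappa/7)/t$ increases with $t$. Treating $r\le0.85$ and $r\ge0.85$ separately gives
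$$J\le0.0443<0.045\le\nu_j\gamma_{ij}/t\quad(j\text{ is S}),\qquad J\le0.079<0.085\le\nu_j\gamma_{ij}/t\quad(j\text{ is M}).$$
By (4), raising $r$ lowers $\Lambda$. It also raises the other two angles. So we may take $r=1$.

**Step 2: two L-vertices.** On $[q,0.8)$, the function $\Lambda(r,1,1)$ increases by (4). Since $F_{\rm LL}(\alpha(q;1,1))=0.0275$, this proves the LL claim. For $r\ge0.8$, (3) gives
$$\Lambda\ge2\big(\tfrac\kappa{42}+\eta\big)-\big(w+\tfrac16\big)\big(\alpha-\tfrac\pi3\big)\ge0.0597-0.377\cdot0.131>0.$$

**Step 3: one L-vertex.** Let vertices 1 and 2 not be L, and suppose for the moment that $w$ is smooth. Put
$$\delta_i=-r_i\partial_i\log\gamma_{12}=\frac{r_i}{2(r_1+r_2+r_3)}+\frac{r_i}{r_1+r_2}-\frac12>0\qquad(i=1,2).$$
Differentiating (4) gives
$$\frac{r_1r_2\,\partial_1\partial_2\Lambda}{\gamma_{12}}=\rho^2-\frac{r_1^2+r_2^2}3+\sum_{i=1,2}\big[(\nu_i-\nu_3)\delta_i-r_iw'(r_i)\big].\tag{12}$$
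If vertex 3 is L with radius 1, then $\delta_1+\delta_2\le\frac13$ and $\rho^2\le0.216(r_1^2+r_2^2)$. So (12) is at most
$$-0.117(r_1^2+r_2^2)+\tfrac1{18}\max\{r_1^2,r_2^2\}+0.07<0.$$
Integrating, and using the symmetry in $r_1,r_2$, we obtain
$$\Lambda(r_1,r_2,r_3)\ge\tfrac12\big[\Lambda(r_1,r_1,r_3)+\Lambda(r_2,r_2,r_3)\big].\tag{13}$$
This extends to our $w$ by pointwise approximation with smooth nondecreasing functions taking values in $[0.01,0.21]$.

Let $f(r)=\Lambda(r,r,1)$ and $\alpha=\alpha(r;r,1)$. Put $n=-\alpha'=1/((1+r)\sqrt{1+2r})$. Then
$$\tfrac12f'=2rh(\alpha)-w'\big(\alpha-\tfrac\pi3\big)+\nu n.$$
Thus $f$ increases on $[q,0.8)$ and on $[p_1,1]$, and $f(q)>0$. On $[0.8,p_1]$ we have $2rh'(\alpha)<0.06$, $|n'|\le n$ and $\nu<0.34$, so $\frac12f''\ge(2\mu-0.4)n>0$. Finally, $f(p)=f'(p)=0$ by (5). Hence $f\ge0$, which completes the proof that $\Lambda\ge0$.

**Step 4: type NN.** Let the S-corner be vertex 3. In (4) and (12), passing from $\Lambda$ to $\Lambda-0.435x$ replaces $\nu_3$ by $\nu_3+0.435$, which exceeds $\nu_1$ and $\nu_2$. So this function increases with $r_3$, and we may take $r_3=q$. Then $\rho^2\le r_1r_2/3$, so the function satisfies (13). We may therefore take $r_1=r_2=r$.

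Put $\zeta=\alpha-\pi/3\ge x+0.1152$. By (3),
$$\Lambda=\sum r_i^2h(\alpha_i)+(w(r)-0.01)\zeta.$$
For $r<0.8$ we have $x<0$. The remaining ranges are as follows.

| range of $r$ | $x\le$ | $\Lambda\ge$ |
|---|---|---|
| $[0.8,0.83]$ | $0.021$ | $0.0763\zeta$ |
| $[0.83,p_1]$ | $0.047$ | $0.1316\zeta$ |
| $[p_1,1]$ | $0.132$ | $0.2\zeta+0.14\zeta^2$ |

The last row uses $h''\ge0.384$ above $\pi/3$ and $h''\ge0.31$ above $0.9235$. In each row $\Lambda\ge0.435x$.

**Step 5: types SL and ML.** The radii are now $(r_v,r,1)$. We first reduce to $r_v=q$, separately for the two entries of the maximum defining $F_X$.

By (4), $\Lambda-0.093x$ increases with $r$ for $r\ge p_1$. For $r\le p_1$ it increases with $r_v$, because
$$(\nu_0+0.093)\Big(1+\frac{q+r}{q+1}\Big)\ge\frac{r^2}6+0.21.$$
The second entry for ML is below $0.093x$ when $x\ge0$ and $z\le-0.013$. Elsewhere both second entries have slope at least $0.46$. So, by (4), $\Lambda$ minus that entry increases with $r_v$.

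Along the family $(q,r,1)$, we have $0<d\alpha/dr\le0.5$, and $d\alpha/dr\le0.4$ for $r\ge0.8$. By (4),
$$\Xi:=\frac{d\Lambda}{d\alpha}=\nu(r)\Big(1+\frac{q+r}{1+r}\Big)-\nu_0+\frac{q+r}\rho\Big[2r^2h(\alpha_2)+rw'(r)\big(\tfrac\pi3-\alpha_2\big)\Big].$$

For $r<0.8$ we have $0.0653+0.299(r^2-q^2)\le\Xi<0.5$. Hence
$$\Lambda-0.093x\ge0.00051-\tfrac12\int_q^{0.8}\big(0.0277-0.299(r^2-q^2)\big)^+dr\ge0.00051-0.00048>0.$$
Also, $\Lambda-0.5x$ decreases to its value $-0.02480$ at $0.8^-$. This proves the SL claim.

On $[0.8,p_1]$, the square bracket is at least $-0.003$ and has derivative greater than $0.9$, so the last term of $\Xi$ increases. Therefore $d\Xi/dr\ge3.7$ and $d\Xi/d\alpha\ge9$. Since $\Xi(p)=\sigma$ by (5), we get $\Lambda\ge\Lambda_M+\sigma z+3z^2$ on this interval.

At $p_1$, the table in §2 gives $\Lambda-\Lambda_M-\sigma z>0.0011$. We have $\Xi\ge0.527$ on $[p_1,0.9]$, where $\alpha$ changes by less than $0.014$. We have $\Xi>\sigma$ on $[0.9,1]$. So $\Lambda-\Lambda_M-\sigma z>0.0006$ on $[p_1,1]$.

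Finally, $\Lambda>0.093x$ at $r=0.8$, and $\Xi>0.25$ from there on. This proves the ML claim. ∎

## 7. Proposition A for narrow triangles

We prove that $\Phi:=\Lambda-\sum\varphi_i\ge0$ on the closed set of triangles with $r_i+r_j\le|ij|\le R_i+R_j$. These triangles are nondegenerate. If some side equals $R_i+R_j$, then $\Phi\ge0$ by Lemma 2 and §5.

Put $\lambda_i=\frac12r_i^2+\nu_i$. Then $0.299\le\lambda_i\le0.877$, and $\lambda_i\le0.437$ at S-vertices. For fixed radii,
$$\Lambda=\operatorname{area}-\sum\lambda_i\theta_i+\text{const}.$$

### Reduction to two tight sides

Suppose sides $13$ and $23$ are not tight. Move vertex 3 towards vertex 1. Then $\theta_1$ is fixed and $\theta_2$ decreases. Moreover,
$$\frac{d\Phi}{d\theta_2}\ge\tfrac12|23|^2-(\lambda_2+\varphi_2')+\lambda_3\ge0.867-1.067+0.299>0.$$
So $\Phi$ decreases until another side becomes tight or long. Doing this at most twice, we may assume that two sides are tight.

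Let them meet at $v$, with angle $\theta$ and lengths $a=r_v+r_1$ and $b=r_v+r_2$. Let $c=|12|$. The angle $\theta$ ranges over $[\alpha,\bar\theta]$, where the triangle is tight at $\alpha$ and $c=R_1+R_2$ at $\bar\theta$. We know that $\Phi\ge0$ at both ends.

Put $\omega=-d\theta_1/d\theta=\frac12+\frac{b^2-a^2}{2c^2}\in(0,1)$. Both other angles decrease as $\theta$ increases, and
$$\Lambda'=\tfrac12ab\cos\theta+\omega\lambda_1+(1-\omega)\lambda_2-\lambda_v,\tag{14}$$
$$\Lambda''=-\tfrac12ab\sin\theta\Big[1-\frac{2(\lambda_2-\lambda_1)(b^2-a^2)}{c^4}\Big]<0.$$
The sign follows from $|\lambda_2-\lambda_1|\le0.578$, $|b^2-a^2|\le1.25$ and $c^4>3$.

For $\theta\ge\theta_0$ we have the stronger bound
$$\Lambda''\le-2q^2\sin\theta.\tag{15}$$
To see this, let $b\ge a$, so that $\frac12ab-2q^2\ge\frac12a(b-a)$. It suffices to show $0.578\,b(a+b)/c^4\le\frac12$. Since $c\ge(a+b)\sin(\theta_0/2)$ and $a,b\ge2q$, the left side is below $0.46$.

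### Small openings at an S-vertex

**Lemma 4.** *Suppose $v$ is an S-corner of type $X\in\{\rm SL,ML,LL\}$ with both its sides tight, and $\theta_0\le\theta\le\theta_X$. Then $\Lambda\ge F_X(\theta)$.*

*Proof.* Keep $\theta$ fixed and the two sides tight. Lower $r_v$ to $q$, and then raise each L-radius to 1. If the triangle becomes tight on the way, stop and apply Lemma 3. We check that these moves lower $\Lambda$.

Since $r_1,r_2\ge r_v$ and $\theta\le1.39$,
$$\frac{\partial\Lambda}{\partial r_v}\ge r_v\Big[2\sin\theta-\theta-\tfrac13\big(\kappa+\theta-\tfrac\pi3\big)\Big]-\frac{|\lambda_1-\lambda_2|\,|a-b|}{c^2}\ge0.23-0.12>0.$$
If $r_v=q$ and vertex 1 is L, then
$$\begin{aligned}\frac{\partial\Lambda}{\partial r_1}&=q\tan\tfrac\theta2\,\sin^2\theta_1-r_1\big(\theta_1-\sin\theta_1\cos\theta_1+\tfrac{2\kappa}7\big)-\frac{\nu_2\sin\theta_1}c\\&\le0.55\sin^2\theta_1-0.8(\theta_1-\sin\theta_1\cos\theta_1+0.092).\end{aligned}$$
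The last expression is largest at $\tan\theta_1=0.6875$, where it is below $-0.005$.

It remains to treat the radii $(r_v,r_1,r_2)=(q,r,1)$.

*Type LL.* By (14), $\Lambda$ increases with $\theta$, so $\Lambda\ge0.0275$. At $\theta_*$ it has value $\Lambda_*$ and derivative $\sigma$. Since $\Lambda''\ge-1.38$, we get $\Lambda\ge F_{\rm LL}$.

*Type SL.* As $\Lambda$ is concave and $F_{\rm SL}$ is convex, it suffices by Lemma 3 to check $\theta=1.34$. At this angle,
$$-\partial\theta_1/\partial r=\sin\theta_1/c\in[0.428,0.464],$$
and hence $\theta_1\ge1.044-0.47(r-q)$. Also
$$\frac{\partial\Lambda}{\partial r}\le0.8073-0.428\big(0.49-\tfrac23r^2\big)-r\big(\tfrac43\theta_1-0.2416\big).$$
After inserting the bound on $\theta_1$, the right side is convex in $r$ and negative at $q$ and $0.8$. So $\Lambda$ is at least its value at $r=0.8^-$, which is $0.06477>F_{\rm SL}(1.34)$.

*Type ML.* Put $E=\Lambda-\Lambda_M-\sigma z$. Since $\omega\ge\frac12$ and $\lambda_1>\lambda_2=\frac12$, (14) gives
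$$E'\ge1.2095\cos\theta-0.332\quad(r\ge0.8),\qquad E'\ge1.2414\cos\theta-0.276\quad(r\ge p).$$
In particular $\Lambda'>0.093$, so the bound $\Lambda\ge0.093x$ persists from the tight position. We must show $E\ge\psi$, which also holds at the tight position.

If $r\ge p$, then $E'>0.11>\psi'$ for $z\le z_0$, and $E'>0$ up to $\theta=1.325$. This suffices.

If $r<p$, the tight position has $z<0$, and $E'>0.044$ for $z\le z_0$. So $E\ge\psi$ for $z\le0$, and $E\ge0.044z\ge3z^2$ on $[0,z_0]$. Furthermore,
$$E(1.325)\ge1.2095(\sin1.325-\sin\alpha_*)-0.332(1.325-\alpha_*)>0.0009.$$
Concavity gives $E\ge0.0006$ on the remaining interval. ∎

### Completion of the proof

First consider the initial range of $\theta$, possibly empty, in which an S-vertex other than $v$, say vertex 1, has $\theta_1>\theta_0$. The angles $\theta_1,\theta_2$ are acute, and
$$\sin\theta_2=\frac ab\sin\theta_1>\frac{2q}{1+q}\sin\theta_0=\sin(\pi-2\theta_0).$$
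Hence $\theta<\theta_0$, so $\varphi_v$ is constant in this range.

Using $b\cos\theta=a-c\cos\theta_1$ and $c\le R_1+R_2$, we get $b\cos\theta\ge r_v-0.187$. By (14),
$$\Lambda'\ge\tfrac12(r_v+q)(r_v-0.187)+0.299-\big(\tfrac23r_v^2+0.21\big)>0.$$
The payments at vertices 1 and 2 do not increase with $\theta$. So $\Phi$ increases from its nonnegative value at $\alpha$ throughout this range.

On the rest of $[\alpha,\bar\theta]$, the payments at vertices 1 and 2 are constant, and $\Phi\ge0$ at both ends. Concavity of $\Lambda$ then gives $\Phi\ge0$ wherever $\varphi_v$ takes its minimum value. This settles the case where $v$ is not S, and the case $\theta\le\theta_0$.

Finally, let $v$ be S and $\theta\ge\theta_0$. The other two payments now vanish. The cosine rule gives
$$\cos\bar\theta\ge-\frac{(r_1-q)^2+(r_2-q)^2}{2ab}>-0.07>-\frac{0.08}{2q^2},$$
so $G$ and $G^+$ have not reached their constant parts at $\bar\theta$. By (15), the functions $\Lambda-G$ and $\Lambda-G^+$ are concave on $[\max\{\alpha,\theta_0\},\bar\theta]$.

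For types SL⁻ and NN, this proves $\Phi\ge0$, since it holds at both endpoints. For the other three types, Lemma 4 covers $\theta\le\theta_X$, and the same concavity covers $[\theta_X,\bar\theta]$.

This completes the proof of Proposition A, and with it the proof of the theorem. ∎
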